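\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\mix}{\mathrm{mix}}

\begin{document}
\title{On manifolds with positive Einstein tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that positivity of the Einstein tensor is preserved by surgeries of codimension three in dimension $n\ge5$. Hence every closed simply connected manifold of dimension $n\ge 5$ with positive scalar curvature has a metric with positive Einstein tensor.
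\end{abstract}
\maketitle

\noindent{\bf R\'esum\'e :} Toute vari\'et\'e ferm\'ee simplement connexe de dimension $n\ge5$ \`a courbure scalaire strictement positive admet une m\'etrique dont le tenseur d'Einstein est d\'efini positif.

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$, with Ricci tensor $\Ric_g$ and scalar curvature $R_g$. Its {\it Einstein tensor} is
\[T_g=\frac{R_g}2\,g-\Ric_g .\]
For a unit vector $v$, the number $T_g(v,v)$ is the sum of the sectional curvatures of the coordinate planes of an orthonormal basis of $v^\perp$. In terms of the Schouten tensor $S_g$ we have $T_g=(n-2)(\s_1(g)g-S_g)$, so that $T_g>0$ is the ellipticity condition for the $\s_2$-Yamabe equation. It is known (see \cite{BL}) that
\[\s_1(g)>0,\ \s_2(g)>0\quad\Longrightarrow\quad T_g>0\quad\Longrightarrow\quad R_g>0 .\]
We call $g$ {\it admissible} if $T_g$ is positive definite at every point. Our subject is the following

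\medskip
\noindent{\it Existence problem:} Which closed manifolds of positive scalar curvature carry an admissible metric? In particular, do all the simply connected ones?
\medskip

When $n=3$, admissibility means positive sectional curvature, so $S^1\times S^2$ has no admissible metric. For the scalar curvature, the simply connected case with $n\ge5$ was settled by Gromov-Lawson \cite{GL} and Stolz \cite{St}, by means of surgeries of codimension at least $3$. Labbi \cite{L1} proved that admissibility is preserved by surgeries of codimension at least $4$. See also \cite{Ho} and \cite{L2}. He deduced a positive answer for $n\ge7$ when $M$ is $2$-connected, and when $M$ is simply connected and non-spin with $\pi_2(M)=\mathbb Z_2$. A general $\pi_2$ requires codimension $3$. There the general surgery theorem of Hoelzel \cite{Ho} does not apply, because the Einstein tensor of the model neck $\R^{n-2}\times S^2$ vanishes along $S^2$.

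A related condition is {\it $k$-positive Ricci curvature}, which means that the sum of the $k$ smallest Ricci eigenvalues is positive. An admissible metric has $(n-2)$-positive Ricci curvature. Wolfson \cite{W} proved a surgery theorem in codimension at least $\max\{n+2-k,3\}$, and solved the simply connected problem for $k=n-1$, $n\ge5$. See also \cite{CW}. The work closest to ours on the borderline case is that of Chen-Zhang \cite{CZ}, who obtained positive sums of Ricci eigenvalues on products of tori and spheres. In particular, they perturbed the product metric of $\mathbb T^2\times S^2$ to one of $2$-positive Ricci curvature.

We solve the simply connected problem in all dimensions $n\ge5$.

\begin{thm}\label{main}
A closed simply connected manifold $M$ of dimension $n\ge5$ carries a metric with positive Einstein tensor if and only if it carries a metric of positive scalar curvature. Equivalently, $M$ is non-spin, or $M$ is spin and $\alpha(M)=0\in KO_n$.
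\end{thm}

This follows from a surgery theorem, valid for any fundamental group.

\begin{thm}\label{surgery}
Let $M$ be a closed manifold of dimension $n\ge5$ with an admissible metric. Every manifold obtained from $M$ by a surgery of codimension at least $3$ has an admissible metric.
\end{thm}

The codimension is optimal, since the torus is obtained from the sphere by surgeries of codimension at least $2$.

Our starting point is the gluing construction of Ge-Wang \cite[Section 6]{GW} for the $\s_2$-Yamabe problem, which goes back to \cite{GL}. Keeping $\s_1$ and $\s_2$ positive throughout, they open a conical singularity, use the large curvature of the cone to cut off the background metric, and replace the tip by a model piece. We carry out this plan along a sphere.

Let $g$ be admissible and let $\Sigma\cong S^{n-3}$ be an embedded sphere with an orthonormal framing of its normal bundle. Let $\mathcal U$ be a small tube about $\Sigma$, with Fermi coordinates $x\in\Sigma$, $r=\mathrm{dist}(\cdot,\Sigma)$ and $y\in S^2$, and let $\s$ be the unit round metric of $S^2$. Consider a metric $h$ on $\Sigma$ and a smooth function $c:\Sigma\to(0,1)$. We say that $(h,c)$ is {\it attainable} if $M\setminus\Sigma$ has an admissible metric which equals $g$ outside a compact subset of $\mathcal U$ and equals
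\begin{equation}\label{end}
h+\frac{dr^2}{c\,e^{-b\sqrt r}}+r^2\s
\end{equation}
for small $r$, with some constant $b>0$. The smaller $c$ is, the thinner is the cone. The first step is

\begin{pro}\label{pro1}
Let $n\ge5$. For every metric $h$ and every constant $c\in(0,1)$, the pair $(h,c)$ is attainable.
\end{pro}

A radial deformation gives some $c$ close to $1$. In contrast with \cite{GW}, radial deformations can only widen this cone. To narrow it we use a wave which oscillates along $\Sigma$ and depends on the point of $S^2$. The second step is

\begin{pro}\label{pro2}
Let $n\ge5$ and let $h_0$ be the unit round metric of $\Sigma$. There is $\e=\e(n)\in(0,1)$ such that, if $(h_0,\e^2)$ is attainable, then the result of the surgery on $\Sigma$ has an admissible metric.
\end{pro}

Here we combine a corrugation in the spirit of Nash \cite{N} with a rapid rotation of the fibres $S^2$. In both steps the gain is of second order in the amplitude. A second order gain was used for the scalar curvature by Brendle-Marques-Neves \cite{BMN}.

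We record two further consequences.

\begin{cor}\label{cor1}
For every closed manifold $B$ of dimension at least $3$, the product $B\times S^2$ has a metric with positive Einstein tensor. This applies in particular to $\mathbb T^{n-2}\times S^2$, $n\ge5$.
\end{cor}

We do not know whether Theorem \ref{surgery} holds for $n=4$. In that dimension the proof gives the following.

\begin{thm}\label{four}
On closed $4$-manifolds, the existence of a metric of $2$-positive Ricci curvature is preserved by surgery on circles. Every finitely presented group is the fundamental group of a closed $4$-manifold of $2$-positive Ricci curvature.
\end{thm}

Section 2 contains the curvature formulas. We open the cone in Section 3 and narrow it in Section 4, which proves Proposition \ref{pro1}. Proposition \ref{pro2} is proved in Section 5, and the theorems in Section 6.

\section{Fibred metrics and ideas of proof}

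Put $m=n-2$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. On $S^2\subset\R^3$ we write $P=y_1^2+y_2^2=1-y_3^2$. The symbols $\n$ and $\Delta$ without index refer to $\s$. Symmetric tensors on $S^2$ are identified with endomorphisms by $\s$, and ${}^\circ$ denotes the trace-free part. Scalars are identified with multiples of the identity.

Let $x^1,\dots,x^m$ be local coordinates on a manifold $B$. Let $K=K_i\,dx^i$ be a $1$-form on $B$ with values in the Killing fields of $\s$, and set
\[D_i=\p_i+K_i,\qquad \Omega_{ij}=[D_i,D_j].\]
Given a positive definite matrix $\gamma_{ij}(x,y)$ and a function $\rho(x)>0$, define a metric on $B\times S^2$ by
\begin{equation}\label{fib}
g(D_i,D_j)=\gamma_{ij},\qquad g(D_i,U)=0,\qquad g(U,U')=\rho^2\s(U,U'),
\end{equation}
where $U,U'$ are vector fields on $S^2$. Set
\[w=\tfrac12\log\det\gamma,\qquad \ell=\log\rho,\qquad W=w+2\ell,\qquad \ell^i=\gamma^{ij}\ell_j,\]
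\[\Gamma^k_{ij}=\tfrac12\gamma^{kl}(D_i\gamma_{jl}+D_j\gamma_{il}-D_l\gamma_{ij}),\qquad
Z_{ij}=\tfrac12\Omega_{ij}-\tfrac12\rho^{-2}\n\gamma_{ij},\]
\[\Phi(U)^j_i=\tfrac12\gamma^{jk}\big(U\gamma_{ik}-\rho^2\s(\Omega_{ik},U)\big),\qquad Q(U,U')=\tr\big(\Phi(U)\Phi(U')\big),\]
and
\begin{equation}\label{S}
\cS=D_k(\gamma^{ij}\Gamma^k_{ij})+\gamma^{ij}\big(\Gamma^k_{il}\Gamma^l_{jk}+\Gamma^k_{ij}D_kW-D_iD_jW-2\ell_i\ell_j\big).
\end{equation}
We denote by $T^\cH$, $T^\cV$, $T^\mix$ the horizontal, vertical and mixed blocks of $T_g$ in a $g$-orthonormal frame, and likewise for $\Ric$.

\begin{lem}\label{curv}
The metric (\ref{fib}) satisfies
\begin{align}
\Ric(D_i,D_j)={}&D_k\Gamma^k_{ij}+\Gamma^k_{ij}D_kW-D_iD_jW-\Gamma^k_{il}\Gamma^l_{jk}-2\ell_i\ell_j\label{hh}\\
&+\dv_\s Z_{ij}+Z_{ij}w-\Phi(Z_{kj})^k_i-\Phi(Z_{ki})^k_j,\notag\\
\Ric(U,D_i)={}&D_j\big(\Phi(U)^j_i\big)-\Phi([D_j,U])^j_i+\Phi(U)^j_iD_jw-\Gamma^k_{ij}\Phi(U)^j_k\label{hv}\\
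&+\ell_i\,Uw-UD_iw-\rho^2\s(\Omega_{ij},U)\ell^j,\notag\\
\Ric(U,U')={}&(1-\rho^2\Delta_g\ell)\,\s(U,U')-\n^2w(U,U')-Q(U,U').\label{vv}
\end{align}
Moreover, with $\cL w=\n^2w-(\Delta w)\s$,
\begin{equation}\label{TV}
2T^\cV=\cS-\rho^{-2}|\n w|^2-\tfrac12\rho^2|\Omega|^2+2\rho^{-2}(\cL w+Q^\circ).
\end{equation}
\end{lem}

\begin{proof}
The Koszul formula gives
\[\n^g_{D_i}D_j=\Gamma^k_{ij}D_k+Z_{ij},\qquad \n^g_UD_i=\Phi(U)^j_iD_j+\ell_iU,\]
\[\n^g_{D_i}U=\n^g_UD_i+[D_i,U],\qquad \n^g_UU'=\n_UU'-\rho^2\s(U,U')\ell^iD_i .\]
The volume form is $e^Wdx\,dvol(\s)$. Hence, for vertical $Z$,
\[\dv_g(X^iD_i+Z)=D_iX^i+X^iD_iW+\dv_\s Z+Zw .\]
We insert these formulas in the identity
\[\Ric(X,X')=\dv_g(\n^g_XX')-X(\dv_gX')-\tr(\n^gX\circ\n^gX').\]
For the pairs $(D_i,D_j)$, $(U,D_i)$ and $(U,U')$ the trace equals, respectively,
\begin{gather*}
\Gamma^k_{il}\Gamma^l_{jk}+2\ell_i\ell_j+\Phi(Z_{kj})^k_i+\Phi(Z_{ki})^k_j,\\
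\Gamma^k_{ij}\Phi(U)^j_k-\rho^2\s(U,Z_{ji})\ell^j+\Phi(\ell_jU+[D_j,U])^j_i+\ell_i\dv_\s U,\\
\tr(\n U\circ\n U')+Q(U,U')-\ell^iD_i\big(\rho^2\s(U,U')\big).
\end{gather*}
This yields (\ref{hh})--(\ref{vv}). Now take the trace of (\ref{hh}). The first line gives $\cS$, because $-(D_k\gamma^{ij})\Gamma^k_{ij}=2\gamma^{ij}\Gamma^k_{il}\Gamma^l_{jk}$. With norms taken by $\gamma$ and $\s$, the second line gives
\[-\rho^{-2}\big(\Delta w+\tfrac12|\n\gamma|^2\big)-\rho^{-2}|\n w|^2+\tfrac12\rho^{-2}|\n\gamma|^2-\tfrac12\rho^2|\Omega|^2 .\]
Since the fibre has dimension two, $2T^\cV=\tr\Ric^\cH-2(\Ric^\cV)^\circ$. Together with (\ref{vv}) this is (\ref{TV}).
\end{proof}

By (\ref{TV}), $\cS$ does not depend on the coordinates. If $K=0$, or if $\gamma$ is independent of $y$, then $\cS$ equals
\[S(\gamma,\rho):=R_\gamma-2\rho^{-1}\Delta_\gamma\rho,\]
computed on $B$ for fixed $y$. Completing the square, we see that $g$ is admissible wherever
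\begin{equation}\label{schur}
T^\cH\ge d>0\qquad\hbox{and}\qquad T^\cV>d^{-1}|T^\mix|^2
\end{equation}
for some number $d$. For a linear function $Y$ on $S^2$ we have $\n^2Y=-Y\s$, and therefore
\begin{equation}\label{L}
\cL Y=Y\s,\qquad \cL(y_3^2)=2\,dy_3\otimes dy_3+2(y_3^2-P)\s\ \ge\ 2(y_3^2-P)\s .
\end{equation}

Next we consider radial metrics. A dot stands for $r\p_r$.

\begin{lem}\label{radial}
Let $g=h+V^{-1}dr^2+r^2\s$, where $h$ is a metric on $\Sigma$, $r<1$ and $0<V(x,r)<1$. In the splitting $T\Sigma\oplus\R\p_r\oplus TS^2$,
\begin{equation}\label{rad}
r^2T_g=\diag\big(1-V-\dot V,\ 1-V,\ -\tfrac12\dot V\big)+O(r).
\end{equation}
The constant depends only on $h$ and on a bound $C_0$ for the first two $x$-derivatives of $\log V$. In particular, if $V\le\bar c<1$ and $\dot V\le-b'\sqrt r$ with $b'>0$, then $g$ is admissible for $r<r_*(h,C_0,\bar c,b')$.
\end{lem}

\begin{proof}
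The slices of $\gamma=h+V^{-1}dr^2$ are totally geodesic, and $\Ric_\gamma=O(1)$. For $\nu=\sqrt V\p_r$ and $X\in T\Sigma$, the Hessian of $r$ has the components $\dot V/(2r)$ on $(\nu,\nu)$, $X\sqrt V$ on $(\nu,X)$, and $0$ on $T\Sigma$. Now use $\Ric^\cH=\Ric_\gamma-2r^{-1}\n^2_\gamma r$, $\Ric^\cV=(1-V)r^{-2}-r^{-1}\Delta_\gamma r$ and $\Ric^\mix=0$.
\end{proof}

By (\ref{rad}), $V$ has to grow as we approach $\Sigma$, up to a small error. This is why a radial neck cannot be made thin. We shall instead let $\gamma$ depend on $y$. In (\ref{TV}) the terms with the factor $\rho^{-2}$ are the dangerous ones. We keep them small by making $\det\gamma$ nearly independent of $y$, and the map $y\mapsto\gamma(x,y)$ conformal or nearly so. Conformality needs three directions in the base, whence $n\ge5$. We keep (\ref{hv}) small by making the perturbation of $\gamma$ divergence free to leading order. The term $\Gamma\Gamma$ in (\ref{S}) then provides the gain.

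\section{Opening a cone}

\begin{lem}\label{open}
Let $h$ be the metric induced by $g$ on $\Sigma$. Then $(h,c)$ is attainable for some constant $c$.
\end{lem}

\begin{proof}
Write $g=dr^2+g_r$. For $0<b\le1$ and small $r_0$ set
\[g_V=V^{-1}dr^2+g_r,\qquad V=\exp\big(-b\,\chi(r/r_0)(1+\sqrt r)\big).\]
Let $\mathcal A$ be the shape operator of the level sets of $r$ for $g$, and let $\Pi$ be the orthogonal projection onto $TS^2$. Then $\mathcal A=\Pi/r+O(1)$, and $\Ric_{g_r}=\Pi/r^2+O(1/r)$ by the Gauss equation. For $\nu=\sqrt V\p_r$ and $X$ tangent to a level set,
\begin{align*}
\Ric_{g_V}(\nu,\nu)&=V\Ric_g(\p_r,\p_r)-\tfrac12V'\tr\mathcal A,\\
\Ric_{g_V}(\nu,X)&=\sqrt V\,\Ric_g(\p_r,X),\\
\Ric_{g_V}(X,X)&=V\Ric_g(X,X)+(1-V)\Ric_{g_r}(X,X)-\tfrac12V'g_r(\mathcal AX,X).
\end{align*}
Hence for $r\le r_0$, in corresponding orthonormal frames,
\begin{equation}\label{diff}
r^2(T_{g_V}-T_g)=\diag\big(1-V-\dot V,\ 1-V,\ -\tfrac12\dot V\big)+O(br).
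\end{equation}
The diagonal entries are at least $b\sqrt r/(4e^2)$. So we can fix $r_0$, independent of $b$, such that (\ref{diff}) is positive for $r\le r_0$. Then we fix $b$ so small that $g_V$ is also admissible for $r_0\le r\le2r_0$.

Let $g^0=h+dr^2+r^2\s$. The tensor $g-g^0$ is smooth on $\mathcal U$ and vanishes along $\Sigma$. For small $\lambda$ consider $g_V+\chi(r/\lambda)(g^0-g)$. For $r\le\lambda$ it is the metric (\ref{end}) with $c=e^{-b}$, for which $r^2T\ge C^{-1}\sqrt r$ by (\ref{rad}). For $\lambda\le r\le2\lambda$, after rescaling by $\lambda^{-2}$, it differs from (\ref{end}) by $O(\lambda)$ in $C^2$. This changes $r^2T$ by $O(\lambda)$. So the metric is admissible when $\lambda$ is small.
\end{proof}

\begin{lem}\label{raise}
If $(h,c)$ is attainable, then so is $(h_1,c_1)$ for every metric $h_1$ and every constant $c_1\in(\max c,1)$.
\end{lem}

\begin{proof}
Let $c_2=\max c$. Applying Lemma \ref{radial} to
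\[V=e^{-b\sqrt r}c\,(c_2/c)^{\chi(r/\lambda)}\]
with $\lambda$ small, we see that $(h,c_2)$ is attainable.

Let $\tilde\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-3]$ and to $0$ on $[-\frac12,\infty)$, with $\tilde\chi'<0$ on $[-2,-1]$. For large $L$ consider $h_r+V^{-1}dr^2+r^2\s$, where
\[h_r=h+\chi\Big(3+\frac{\log r}L\Big)(h_1-h),\qquad V=e^{-b\sqrt r}c_2\,(c_1/c_2)^{\tilde\chi(L^{-1}\log r)}.\]
Lemma \ref{radial} applies outside the region $-2L\le\log r\le-L$. In that region $T^\mix=0$ and $r^2T^\cH=1-V+O(1/L)$. With $k=\frac12h_r^{-1}\dot h_r$, the formula $2T^\cV=S(\gamma,r)$ reads
\[2r^2T^\cV=r^2R_{h_r}-\dot V(1+\tr k)-V\big(2\tr\dot k+(\tr k)^2+|k|^2\big).\]
Here $-\dot V\ge1/(CL)$, $k=O(L^{-1})$ and $\dot k=O(L^{-2})$. Hence $T^\cV>0$ for large $L$.
\end{proof}

\section{Narrowing the cone}

We first construct a model on $(0,\infty)\times\R^2\times S^2$, with coordinates $(s,z,z',y)$. In the model a dot stands for $s\p_s$. Fix $0<c_-<c_+<1$. Choose a smooth function $\beta\ge0$, $\beta\not\equiv0$, supported in $[1,2]$ and so small that
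\begin{equation}\label{beta}
s^2|\beta''|+(2+4/c_-)\beta\le s^2e^{-2s}.
\end{equation}
Set $\mu(s)=\beta(s)+2\int_s^\infty\beta(u)\,du/u$. Then $\mu=0$ for $s\ge2$, $\mu$ is a constant $\mu_0>0$ for $s\le1$, and
\begin{equation}\label{mu}
\ddot\mu+\dot\mu=s^2\beta''-2\beta .
\end{equation}
For small $\delta>0$ put
\[L=\delta^{-2/3},\qquad \eta=\delta^{17/6},\qquad I=[e^{-3L},3L].\]
The exponents are chosen so that
\begin{equation}\label{exp}
\delta^3+\delta L^{-3}+\delta^2L^{-2}=o(\eta),\qquad \eta L=o(\delta^2).
\end{equation}
Let $v(s)$ be smooth, with $-\eta\le\dot v\le0$ everywhere, $\dot v=-\eta$ on $I$, $v=1$ for $s\ge4L$, and $v$ equal to a constant $v_0$ for $s\le e^{-4L}$. Then $1\le v_0\le1+5\eta L$. Put
\[\tau_0=\chi(-L^{-1}\log s),\qquad\tau=\tau_0\,\chi(s/L),\qquad\varphi=\tau e^{-s},\]
\[Y_1=y_1\cos z+y_2\sin z,\qquad Y_2=-y_1\sin z+y_2\cos z .\]
Note that $\p_zY_1=Y_2$, $\p_zY_2=-Y_1$ and $Y_1^2+Y_2^2=P$. For parameters $c\in[c_-,c_+]$ and $t\in[0,\delta]$ define
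\[G=1+t\varphi Y_1-t^2\mu,\qquad F=t\varphi Y_2,\qquad E=(1+F^2)/G,\]
\[\psi=\psi_1+t^2\beta y_3^2,\qquad \psi_1=\frac{tc}2\Big(\dot\tau_0+\big(1-\frac c2\big)\ddot\tau_0\Big)Y_1 .\]
With $\omega=ds/\sqrt v$ and $\alpha=\varphi(\cos z\,\omega+\sin z\,dz)$, the model is
\begin{equation}\label{model}
g_{c,t}=e^\psi\big(E\omega^2+2F\omega\,dz+G\,dz^2\big)+(dz'+ty_3\alpha)^2+cs^2\s .
\end{equation}

\begin{lem}\label{lemmodel}
If $\delta$ is small, then for all $c\in[c_-,c_+]$ and $t\in[0,\delta]$ the product of $g_{c,t}$ with the Euclidean space $\R^{m-3}$ is admissible on $\{s\in I\}$.
\end{lem}

\begin{proof}
We apply Lemma \ref{curv} with $K=0$ and $\rho^2=cs^2$. Here $w-\psi$ is independent of $y$. All estimates are uniform in $c,t,z,y$ and $s\in I$ as $\delta\to0$. The function $\psi_1$ is supported in $\{s\le e^{-L}\}$, and $(s\p_s)^j\psi_1=O(\delta L^{-1-j})$. We have
\[|\dot\varphi|+|\ddot\varphi|+s\varphi+s|\dot\varphi|+|\dot\mu|+|\ddot\mu|\le C(L^{-1}+se^{-s/2}).\]
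Since $0\le v-1\le\eta(\log4L+|\log s|)$, we also have
\begin{equation}\label{v}
(v-1)(L^{-1}+se^{-s/2})\le C\eta\log L .
\end{equation}
In particular,
\begin{equation}\label{defect}
\vartheta:=\sqrt v\,\dot\varphi+s\varphi=(\sqrt v-1)\dot\varphi+\dot\tau e^{-s}=O(L^{-1}).
\end{equation}

{\it The horizontal and mixed blocks.} The coframe $(\omega,dz,dz')$ consists of closed forms, so it comes from coordinates. In these coordinates
\[\gamma=\mathrm{Id}+t\varphi\mathsf A+\psi_1\diag(1,1,0)+O(\delta^2),\qquad
\mathsf A=\begin{pmatrix}-Y_1&Y_2&y_3\cos z\\ Y_2&Y_1&y_3\sin z\\ y_3\cos z&y_3\sin z&0\end{pmatrix}.\]
The error keeps its size under $s\p_s$, $s\p_z$ and $\n$. Thus, on the scale $s$, the model is $O(\delta)$-close in $C^2$ to the product of a Euclidean space with the cone $ds^2+cs^2\s$. Hence
\begin{equation}\label{m1}
s^2T^\cH=\frac{1-c}c+O(\delta).
\end{equation}
The Euclidean divergence of $\varphi\mathsf A$ is $s^{-1}\vartheta\,(-Y_1,Y_2,y_3\cos z)$. Moreover $\Phi=O(\delta)$, $s\Gamma^k_{ij}=O(\delta)$ and $\delta^2\le\delta/L$. So (\ref{hv}) and (\ref{defect}) give
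\begin{equation}\label{m2}
s^2|T^\mix|=O(\delta/L).
\end{equation}

{\it The tensor $Q$.} We have $\tr(U\mathsf A\cdot U'\mathsf A)=2\s(U,U')$, and $\mathsf A$ is orthogonal to $\diag(1,1,0)$. Therefore
\begin{equation}\label{m3}
Q^\circ=O(\delta^3+\delta^2L^{-2})=o(\eta).
\end{equation}

{\it The function $\cS$.} Let $\gamma_0=E\omega^2+2F\omega\,dz+G\,dz^2$. Since $d\alpha=s^{-1}\vartheta\sin z\ \omega\wedge dz$, O'Neill's formula and the conformal change of a surface metric give
\begin{equation}\label{m4}
s^2\cS=e^{-\psi}s^2\big(S(\gamma_0,s)-\Delta_{\gamma_0}\psi\big)+O(\delta^2L^{-2}).
\end{equation}
Write $\p=\sqrt v\,\p_s$. As $EG-F^2=1$, the classical formula for the Gauss curvature becomes
\[R_{\gamma_0}=-\p^2G+2\p F_z-E_{zz}+(F_z\,\p G-G_z\,\p F)/G,\]
and $\Delta_{\gamma_0}s=\p(G\sqrt v)-\sqrt vF_z$. Consequently,
\begin{align*}
s^2S(\gamma_0,s)={}&-\big(G+\tfrac12\dot G\big)\dot v-v(\ddot G+\dot G)+2s\sqrt v\,(\dot F_z+F_z)\\
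&-s^2E_{zz}+s\sqrt v\,(F_z\dot G-G_z\dot F)/G .
\end{align*}
The first term is $\eta+o(\eta)$. By (\ref{v}), replacing $v$ by $1$ in the other terms causes an error $O(\delta\eta\log L)=o(\eta)$. We have
\[E=1-t\varphi Y_1+t^2(\varphi^2P+\mu)+O(\delta^3e^{-s}),\]
also after differentiation in $z$. So the terms linear in $t$ add up to
\[-tY_1\big(\ddot\varphi+\dot\varphi+2s(\dot\varphi+\varphi)+s^2\varphi\big)=-tY_1e^{-s}(\ddot\tau+\dot\tau).\]
The quadratic terms add up to $t^2(\ddot\mu+\dot\mu-s\varphi\dot\varphi P)$, and the rest is $O(\delta^3)$. Now $\dot\tau$ vanishes for $e^{-L}\le s\le L$. Dropping terms which are exponentially small in $L$ and using (\ref{mu}), we obtain
\begin{equation}\label{m5}
s^2S(\gamma_0,s)=\eta-t(\ddot\tau_0+\dot\tau_0)Y_1+t^2\big(s^2\beta''-2\beta+s^2\varphi^2P\big)+o(\eta).
\end{equation}
On the support of $\psi_1$ the operator $s\p_z$ contributes $O(e^{-L})$. Hence
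\begin{equation}\label{m6}
\begin{aligned}
s^2\Delta_{\gamma_0}\psi&=\ddot\psi_1-\dot\psi_1+t^2s^2\beta''y_3^2+o(\eta)\\
&=-\frac{tc}2\ddot\tau_0Y_1+t^2s^2\beta''y_3^2+o(\eta).
\end{aligned}
\end{equation}
Both (\ref{m5}) and (\ref{m6}) are $O(\delta/L)$, and so are $\psi$ and $\n\psi$. Thus the factor $e^{-\psi}$ in (\ref{m4}) and the term $|\n w|^2$ in (\ref{TV}) contribute $o(\eta)$.

{\it The vertical block.} By (\ref{L}),
\[\frac2c\cL\psi\ge t\Big(\dot\tau_0+\big(1-\frac c2\big)\ddot\tau_0\Big)Y_1+\frac{4t^2}c\beta(y_3^2-P).\]
We insert this and (\ref{m3})--(\ref{m6}) in (\ref{TV}). The terms linear in $t$ cancel. Since $P+y_3^2=1$, we get
\[2s^2T^\cV\ge\eta+o(\eta)+t^2\Big(\frac4c-2\Big)\beta y_3^2+t^2\Big(s^2\varphi^2+s^2\beta''-2\beta-\frac4c\beta\Big)P .\]
By (\ref{beta}) the last two terms are nonnegative. In view of (\ref{m1}), (\ref{m2}) and (\ref{exp}), condition (\ref{schur}) holds for small $\delta$.
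\end{proof}

We now place this model along $\Sigma$, at a very small scale.

\begin{lem}\label{plant}
Let $\delta$ be small, depending only on $c_-$, $c_+$ and $n$. Suppose that $(h,c)$ is attainable and $c_-\le c\le c_+$. Let $\zeta:\Sigma\to[0,1]$ be smooth and vanish near some point. Then $\big(h',\,c\,v_0(1-\mu_0\delta^2\zeta^2)\big)$ is attainable for some metric $h'$.
\end{lem}

\begin{proof}
The support of $\zeta$ lies in an open set diffeomorphic to $\R^{m-1}$. On this set choose a function $\theta$ without critical points. Let $e^1=d\theta/|d\theta|_h$, and let $e^2$ be a unit $1$-form orthogonal to $e^1$. Let $\kappa>0$ be smooth on $\Sigma$ and equal to $|d\theta|_h$ near the support of $\zeta$. For a large number $\xi$ we substitute
\[s=\frac{\xi\kappa(x)\,r}{\sqrt{c(x)}},\qquad z=\xi\theta(x),\qquad t=\delta\zeta(x),\qquad c=c(x)\]
in the functions $E,F,G,\psi,\varphi,v$. Put $V=c\,e^{-b\sqrt r}v$ and $\tilde\omega=dr/\sqrt V$. We replace (\ref{end}) by
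\begin{align*}
g_\xi={}&e^\psi\big(E\tilde\omega^2+2F\tilde\omega e^1+G(e^1)^2\big)+\big(e^2+ty_3\varphi(\cos z\,\tilde\omega+\sin z\,e^1)\big)^2\\
&+h-(e^1)^2-(e^2)^2+r^2\s .
\end{align*}
Where $\zeta=0$ this is $h+\tilde\omega^2+r^2\s$, so $g_\xi$ is globally defined. For $s\ge4L$ it is (\ref{end}). Thus the metric is changed only where $r=O(1/\xi)$.

Take any sequence $\xi\to\infty$ and points with $s\in I$. After passing to a subsequence, their projections converge to some $x_*\in\Sigma$, and their phases $z$ converge modulo $2\pi$ if $x_*$ lies in the support of $\zeta$. Multiply $g_\xi$ by $\xi^2\kappa(x_*)^2$. Use as coordinates $s$, $y$, and coordinates on $\Sigma$ dilated by the factor $\xi$, the first of which is $z$ if $x_*$ lies in the support of $\zeta$. In these coordinates $c,\kappa,\zeta$ and the rescaled $h,e^1,e^2$ converge smoothly to constants, and $e^{-b\sqrt r}\to1$. So the metrics converge in $C^2$ to the metric of Lemma \ref{lemmodel} with parameters $c(x_*)$ and $\delta\zeta(x_*)$. It follows that $g_\xi$ is admissible on $\{s\in I\}$ for large $\xi$.

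For $s\ge3L$ we have $g_\xi=h+V^{-1}dr^2+r^2\s$. For $s\le e^{-3L}$ we have
\[g_\xi=h'+(G_0V)^{-1}dr^2+r^2\s,\qquad G_0=1-\mu_0\delta^2\zeta^2,\quad h'=h+(G_0-1)(e^1)^2 .\]
Here $V\le c_+v_0<1$, $V$ is bounded away from $0$, and $r\p_rV\le-\frac b2\sqrt r\,V$. The $x$-derivatives of $\log V$ are bounded independently of $\xi$. By Lemma \ref{radial}, $g_\xi$ is admissible in these regions too.
\end{proof}

\noindent{\it Proof of Proposition \ref{pro1}.}
Let $c_0$ be the constant of Lemma \ref{open}, and let $0<c_1<c_0$. Take $c_-=c_1/2$ and $c_+=(1+c_0)/2$. Choose $\zeta_1,\zeta_2$ as in Lemma \ref{plant} with $\max\{\zeta_1,\zeta_2\}\equiv1$. Suppose that a constant $c\in[c_1,c_0]$ occurs in an attainable pair. If $\delta$ is small, independently of $c$, we can apply Lemma \ref{plant} first with $\zeta_1$ and then with $\zeta_2$. Since $v_0=1+o(\delta^2)$, the resulting function is at most
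\[c\,v_0^2(1-\mu_0\delta^2)<c\,(1-\tfrac12\mu_0\delta^2).\]
By Lemma \ref{raise}, the constant on the right also occurs in an attainable pair. Starting from $c_0$, we reach a constant below $c_1$ after finitely many steps. As $c_1$ is arbitrary, Lemma \ref{raise} completes the proof. \qed

\section{Closing a thin cone}

In this section the fibres are very small, and we need $Q^\circ$ to vanish exactly. Set
\[A(y)=\begin{pmatrix}-y_1&y_2&0\\ y_2&y_1&y_3\\ 0&y_3&0\end{pmatrix},\]
and let $J$ be the Killing field with $Jy_1=y_2$, $Jy_2=-y_1$, $Jy_3=0$.

\begin{lem}\label{conf}
For small $|t|$ there are positive symmetric matrices $\mathsf G(t,y)$ of determinant $1$, smooth in $(t,y)$, such that $\mathsf G=\exp(tA)+O(t^3)$ and the tensor $\tr\big((\mathsf G^{-1}d_y\mathsf G)^2\big)$ is a pointwise multiple of $\s$.
\end{lem}

\begin{proof}
We use Moser's method. The tensors $\s^t=t^{-2}\tr\big((e^{-tA}d_ye^{tA})^2\big)$ extend smoothly to $t=0$, with $\s^0=2\s$. They are even in $t$, and they are metrics for small $|t|$. Let $\mathcal K_tX$ be the $\s^t$-trace-free part of the Lie derivative $L_X\s^t$. The operator $\mathcal K_t$ is elliptic. It is surjective, since $S^2$ has no nonzero holomorphic quadratic differential. So
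\[X_t=-\mathcal K_t^*(\mathcal K_t\mathcal K_t^*)^{-1}\big(\hbox{$\s^t$-trace-free part of }\p_t\s^t\big)\]
is smooth in $(t,y)$, and $X_0=0$. Its flow satisfies $\Psi_t=\mathrm{id}+O(t^2)$, and the conformal class of $\Psi_t^*\s^t$ is independent of $t$. Take $\mathsf G(t,y)=\exp\big(tA(\Psi_ty)\big)$.
\end{proof}

\begin{lem}\label{thin}
Let $(B,g_B)$ have dimension $m\ge3$. Let $f>0$, $\theta$, $\zeta$, $\tilde\zeta$ be smooth functions, with $d\theta\ne0$ everywhere and $\tilde\zeta=1$ on the support of $\zeta$. Let $e^1=d\theta/|d\theta|$, $e^2$, $e^3$ be orthonormal $1$-forms. Assume that each point of the support of $\tilde\zeta$ has a chart in which
\[g_B,\quad g_B^{-1},\quad\log f,\quad d\theta,\quad|d\theta|^{-1},\quad\zeta,\quad\tilde\zeta,\quad e^2,\quad e^3\]
have $C^5$ norm at most $\Lambda$. Assume also that, on this support,
\[S(g_B,f)+\zeta^2/16\ge\eta_0>0 .\]
Then for $0<\e\le\e_0(m,\Lambda,\eta_0)$ there is a metric on $B\times S^2$ which is admissible over the support of $\tilde\zeta$ and equals $g_B+\e^2f^2\s$ elsewhere.
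\end{lem}

\begin{proof}
Define the periodic functions
\[q(z)=\tfrac{17}{16}+\cos z,\qquad u(z)=-\tfrac3{64}\cos2z-\tfrac14\cos z .\]
For large $N$ we evaluate them at $z=N\theta$ and set
\[t=\frac{\zeta q}{N|d\theta|},\qquad K=-\tilde\zeta N|d\theta|\frac{q'}q\,e^2\otimes J,\qquad f_N=f\exp\Big(\frac{\zeta^2u}{N^2|d\theta|^2}\Big),\qquad\rho=\e f_N .\]
Let $\gamma_N$ be given by the matrix $\mathsf G(t,y)$ in the coframe $e^1,e^2,e^3$, and by $g_B$ in the orthogonal directions. Then $\det\gamma_N=\det g_B$. Let $\cS_N$ be the function (\ref{S}) for $(\gamma_N,K,\rho)$. It does not depend on $\e$. Below, the constants in $O(\cdot)$ depend only on $m$ and $\Lambda$, and those in $O_N(\cdot)$ also on $N$.

We first expand $\cS_N$. Put $a=tA_{ij}e^ie^j$, so that $\gamma_N=g_B+a+\frac12a^2+O(N^{-3})$. Each derivative $D_i$ costs a factor $N$, and derivatives in $y$ cost nothing. Each term of (\ref{S}) contains at most two derivatives of $\gamma$, and the first two derivatives of $W$ are bounded. Hence the terms of degree at least three in $t$ are $O(1/N)$. The term of degree zero is
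\[S(g_B,f_N)=S(g_B,f)-2\zeta^2u''+O(1/N).\]
The term of degree one is the first variation of $\cS$ at $g_B$ in the direction $a$. We call it $Y_N$. On each fibre it is a linear function of $y$, because Killing fields preserve linear functions.

In the terms of degree two, a derivative falling on one of the data listed in the Lemma leaves $O(1/N)$. So we may compute them at a point with these data frozen. That is, we take $g_B$ Euclidean, $e^i=dx^i$, $W$ constant, $t=t(x^1)$, and $D_i=\p_i$ except for $D_2=\p_2-N|d\theta|(q'/q)J$. Then
\[D_1a=t'A,\qquad D_2a=t'\begin{pmatrix}y_2&y_1&0\\ y_1&-y_2&0\\0&0&0\end{pmatrix},\qquad D_ia=0\quad(i\ge3).\]
Summing over repeated indices, we read off
\begin{equation}\label{divfree}
D_ja_{ij}=0,\qquad|Da|^2=t'^2(4P+2y_3^2),\qquad D_ka_{ij}\,D_ia_{kj}=4t'^2P .
\end{equation}
In this situation $\cS=-D_iD_j\gamma^{ij}+\gamma^{ij}\Gamma^k_{il}\Gamma^l_{jk}$. Its quadratic part is
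\[-\tfrac12D_iD_j(a^2)_{ij}-\tfrac14|Da|^2+\tfrac12D_ka_{ij}\,D_ia_{kj}.\]
Since $(A^2)_{11}=P$, $(A^2)_{12}=0$ and $(A^2)_{22}=1$, this equals
\[-\tfrac12(t^2)''P+t'^2\big(P-\tfrac12y_3^2\big)=-tt''P-\tfrac12t'^2y_3^2 .\]
We have shown that
\begin{equation}\label{SN}
\cS_N=S(g_B,f)+Y_N-\zeta^2\big(2u''+qq''P+\tfrac12q'^2y_3^2\big)+O(1/N).
\end{equation}

Now set
\[\psi=f_N^2\Big(-\frac12Y_N+\frac{\zeta^2}{16}(1+\cos z)^2y_3^2\Big),\qquad\gamma=e^{2\e^2\psi/m}\gamma_N,\]
and let $g$ be the metric (\ref{fib}) defined by $(\gamma,K,\rho)$. It equals $g_B+\e^2f^2\s$ off the support of $\tilde\zeta$. We have $w=\frac12\log\det g_B+\e^2\psi$ and
\[\Phi(U)=\tfrac12\gamma_N^{-1}U\gamma_N+\frac{\e^2}m(U\psi)\,\mathrm{Id}+\big(\hbox{a $\gamma$-skew term of size }O_N(\e^2)\big).\]
The first summand is $\gamma$-symmetric and trace-free, so there are no cross terms in $Q$. By Lemma \ref{conf}, $Q^\circ=O_N(\e^4)$. Thus (\ref{TV}) gives
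\[2T^\cV=\cS_N+2f_N^{-2}\cL\psi+O_N(\e^2).\]
By (\ref{L}), $2f_N^{-2}\cL\psi\ge-Y_N+\frac14\zeta^2(1+\cos z)^2(y_3^2-P)$. Our choice of $q$ and $u$ gives the identities
\[-qq''-\tfrac14(1+\cos z)^2=2u''+\tfrac18+\tfrac1{16}\cos z,\qquad
-\tfrac12q'^2+\tfrac14(1+\cos z)^2=2u''+\tfrac18 .\]
Combining these with (\ref{SN}), we obtain
\begin{equation}\label{gain}
2T^\cV\ge S(g_B,f)+\frac{\zeta^2}{16}-O(1/N)-O_N(\e^2).
\end{equation}

It remains to estimate the other blocks. The $y$-derivatives of $\gamma_N$ are $O(1/N)$. So (\ref{hh}) and (\ref{vv}) give
\begin{equation}\label{gap}
\rho^2\Ric^\cH=O(1/N)+O_N(\e^2),\qquad\rho^2\Ric^\cV=1+O(1/N)+O_N(\e^2).
\end{equation}
Hence $\rho^2T^\cH=1+O(1/N)+O_N(\e^2)$. Let $|U|_\s=1$. Up to $O_N(\e^2)$, the first two terms of (\ref{hv}) add up to
\[\tfrac12\gamma_N^{jk}\,UD_j(\gamma_N)_{ik}+\tfrac12(D_j\gamma_N^{jk})\,U(\gamma_N)_{ik}.\]
This is $O(1/N)$, by the first identity of (\ref{divfree}). Since $\Gamma^k_{ij}=O(1)+O_N(\e^2)$, the other terms of (\ref{hv}) are $O(1/N)+O_N(\e^2)$. Therefore $\rho|T^\mix|=O(1/N)+O_N(\e^2)$. We choose first $N$ large and then $\e$ small. By (\ref{gain}), condition (\ref{schur}) holds with $d=\frac12\rho^{-2}$.
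\end{proof}

\noindent{\it Proof of Proposition \ref{pro2}.}
We first fix data which depend only on $n$. Let $h_D$ be a metric on the disc $D^m$ which near the boundary is the product of $(\Sigma,h_0)$ with an interval. Let $\theta_0$ be a linear coordinate on $D^m$. As $D^m$ is contractible, we can complete $d\theta_0/|d\theta_0|$ to an orthonormal coframe. Choose smooth positive functions $p(s)$ and $f(s)$ such that
\[p=2\ \hbox{ for }s\le1,\qquad p'<0\ \hbox{ on }(1,5),\qquad p=1\ \hbox{ for }s\ge5,\]
and such that $f=1$ for $s\le1$ and $f=s$ for $s\ge2$. The function $S_\infty=-(2pf''+p'f')/f$ is bounded, and it equals $-p'/s>0$ on $[2,4]$. Put $\zeta=\zeta_0\chi(s-1)$ and $\tilde\zeta=\chi(s-2)$. For a large constant $\zeta_0$ there is $\eta_0>0$ with
\[S_\infty+\zeta^2/16\ge2\eta_0\qquad\hbox{for }s\le4 .\]

Suppose now that the end (\ref{end}) has $h=h_0$ and $c=\e^2<\frac12$. For small $\lambda$ put $s=r/\lambda$ and
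\[p_\lambda(s)=p(s)\exp\big(-b(1-\chi(s))\sqrt{\lambda s}\,\big),\qquad0\le s\le6 .\]
Let $B=D^m$ and $g_B=(\e/\lambda)^2h_D$. The length of the product collar of $B$ tends to infinity as $\lambda\to0$. So we can identify a neighbourhood of $\p B=\{s=6\}$ isometrically with
\[\big(\Sigma\times[0,6],\ (\e/\lambda)^2h_0+ds^2/p_\lambda\big).\]
Extend $f,\zeta,\tilde\zeta,S_\infty$ to $B$ by constants. Put $\theta=(\e/\lambda)\theta_0$ and rescale the coframe. As $\lambda\to0$ we have $p_\lambda\to p$ smoothly and $S(g_B,f)\to S_\infty$ uniformly. Hence there is $\Lambda=\Lambda(n)$ such that the hypotheses of Lemma \ref{thin} hold whenever $\lambda$ is small in terms of $\e$ and $b$. We fix $\e=\min\{\e_0(m,\Lambda,\eta_0),\frac12\}$, which depends only on $n$.

Lemma \ref{thin} gives a metric on $D^m\times S^2$ which is admissible off $\{s>4\}$ and equals $g_B+\e^2s^2\s$ for $4\le s\le6$. Multiply it by $(\lambda/\e)^2$. For $4\le s\le 6$ it becomes
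\[h_0+V^{-1}dr^2+r^2\s,\qquad V=\e^2e^{-b\sqrt r}p(r/\lambda).\]
By Lemma \ref{radial} this is admissible for small $\lambda$. For $5\le s\le6$ it coincides with (\ref{end}). So the two metrics glue to an admissible metric on $(M\setminus\{r<6\lambda\})\cup(D^m\times S^2)$, the result of the surgery. \qed

\section{Existence}

\noindent{\it Proof of Theorem \ref{surgery}.}
For codimension at least $4$ this is the theorem of Labbi \cite{L1}; see also \cite[Theorem A]{Ho}. In codimension $3$ we may assume that the framing is orthonormal, and we apply Propositions \ref{pro1} and \ref{pro2}. \qed

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
An admissible metric has positive scalar curvature. If $M$ is spin, positive scalar curvature implies $\alpha(M)=0$ by \cite{Hi}. For the converse we use three known results.
\begin{itemize}
\item[(1)] A closed spin manifold with $\alpha=0$ is spin bordant to the total space of an $\mathbb HP^2$-bundle whose structure group acts by isometries \cite{St}.
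\item[(2)] Every closed oriented manifold of positive dimension is oriented bordant to the total space of a $\mathbb CP^2$-bundle whose structure group acts by isometries \cite{F}.
\item[(3)] Let $M$ be closed and simply connected, of dimension $n\ge5$. Suppose that $M$ is spin and spin bordant to $M_0\ne\emptyset$, or that $M$ is non-spin and oriented bordant to $M_0\ne\emptyset$. Then $M$ is obtained from $M_0$ by surgeries of codimension at least $3$ \cite{GL}.
\end{itemize}
On a bundle as in (1) or (2), take a submersion metric with totally geodesic fibres. The fibres have dimension $k\in\{4,8\}$ and are Einstein, and we scale them to have Einstein constant $\lambda^{-2}$. By O'Neill's formulas, in the horizontal and vertical splitting,
\[T=\lambda^{-2}\diag\Big(\frac k2,\ \frac k2-1\Big)+O(1)\qquad\hbox{as }\lambda\to0 .\]
So the metric is admissible for small $\lambda$. Let $M_0$ be the disjoint union of this total space, which may be empty, and a round sphere. The Theorem follows from (3) and Theorem \ref{surgery}. \qed

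\medskip
\noindent{\it Proof of Corollary \ref{cor1}.}
Let $n=\dim B+2$. The manifold $B\times D^3$ has a handle decomposition with handles of index at most $n-2$. So its boundary is obtained from a union of round spheres by surgeries of codimension at least $3$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{four}.}
Now $m=2$, and we let ``admissible'' mean that the Ricci curvature is $2$-positive. This condition defines an open convex cone of Ricci tensors, which contains those with $T>0$. Hence Lemmas \ref{radial}, \ref{open} and \ref{raise} remain valid. In Lemma \ref{open} one adds to $\Ric_g$ a tensor which lies in this cone, by (\ref{diff}).

We replace (\ref{schur}) by the following criterion. Suppose that the smallest eigenvalue of $\Ric^\cV$ exceeds the largest eigenvalue of $\Ric^\cH$ by at least $d>0$. With $X=\Ric^\mix$ we have $\Ric\ge\diag(\Ric^\cH-d^{-1}XX^*,\ \Ric^\cV-d)$. The two smallest eigenvalues on the right belong to the first block. Since $\tr\Ric^\cH=\tr T^\cV$, the Ricci curvature is $2$-positive provided that
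\begin{equation}\label{crit4}
\tr T^\cV>d^{-1}|T^\mix|^2 .
\end{equation}
This condition does not involve $Q^\circ$.

In Section 4 we delete the square $(dz'+ty_3\alpha)^2$ from (\ref{model}) and the two terms containing $e^2$ from $g_\xi$. Then $\mathsf A$ is replaced by its upper left $2\times2$ block. In Section 5 we replace $A$ by its upper left $2\times2$ block, omit $e^3$, and take $\mathsf G=\exp(tA)$. The estimates for $Q^\circ$ are lost, and the negative term $-\frac12\zeta^2q'^2y_3^2$ disappears from (\ref{SN}). The other estimates are unaffected. So the lower bounds for $2T^\cV$ in Lemmas \ref{lemmodel} and \ref{thin} now hold for $\tr T^\cV$, and the bounds for $T^\mix$ are the same. In Lemma \ref{lemmodel} we have $s^2\Ric^\cH=O(\delta)$ and $s^2\Ric^\cV=(1-c)/c+O(\delta)$, which gives the required gap. In Lemma \ref{thin} the gap is given by (\ref{gap}). Thus (\ref{crit4}) holds in both cases, and Propositions \ref{pro1} and \ref{pro2} follow as before. This proves the first assertion.

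The product $S^1\times S^3$ has $2$-positive Ricci curvature, and this condition is preserved by connected sums \cite{W}. Given a finite presentation, take the connected sum of one copy of $S^1\times S^3$ for each generator. Represent the relators by disjoint embedded circles, whose normal bundles are trivial by orientability. Surgery on these circles gives the required manifold. \qed

\end{document}
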